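\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pa}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ms}{ss}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Convexity of Momentum Maps on $\R^{2n}$\\ without Properness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract.} For every symplectic torus action on the
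standard $\R^{2n}$, the closure of the momentum image is shown to be the
convex cone spanned by the weights at a fixed point. No assumption is made
on the momentum map or on the action at infinity. Passing to the closure is
necessary: we construct a toric action on $\R^6$ whose momentum image is not
convex. The same construction gives non-linearizable circle actions and toric
actions on $\R^4$.}

\section*{Introduction}

Atiyah \cite{At} and Guillemin and Sternberg \cite{GS} proved that the
momentum image of a Hamiltonian torus action on a compact connected manifold
is a convex polytope, and Kirwan \cite{Kir} obtained the non-abelian version.
Most extensions to non-compact manifolds follow Condevaux, Dazord, and Molino
\cite{CDM}. A normal form gives convexity near each orbit, and a topological
principle makes it global. This principle needs a hypothesis at infinity.
The momentum map $\mu$ is proper in \cite{HNP}, proper as a map to a convex
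set in \cite{BK}, and closed in \cite{BOR}. Rump and Santoso \cite{RS} only
require a certain factor $\mu^{\#}$ of $\mu$ to be closed. In other results,
such as Sjamaar's theorem on affine varieties \cite{Sj}, the control at
infinity comes from an additional structure preserved by the group.

Some hypothesis is unavoidable, since one may delete a closed invariant set
from the manifold and thereby make a hole in the image. One can ask, however,
whether the hypothesis may be put on the {\em symplectic manifold alone}, so
that convexity holds for all actions on it. We answer this question for the
standard phase space $V=\R^{2n}$. Karshon and Ziltener \cite{KZ} showed that
a compact group action on $V$ with proper momentum map is linearizable. In
the non-proper case we know of no earlier convexity result, nor of a proof
that a local minimum of the Hamiltonian of a circle action is a global one.

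Let a torus $T=\ft/\Lambda$ of dimension $k\ge1$ act smoothly and effectively
on $(V,\omega)$ by symplectomorphisms $\varphi_g$. There is a fixed point
(\cite{Br}, chap.~IV, \S1), which we move to the origin. Let
$\mu\colon V\to\ft^*$ be the momentum map with $\mu(0)=0$, our sign convention
being $\omega(X_H,\cdot)=dH$. In suitable linear symplectic coordinates
$V=\C^n$, the linearized action has the momentum map
$$\mu^0(z)=\pi\sum_{j=1}^n|z_j|^2\alpha_j .$$
The weights $\alpha_j\in\Lambda^*$ span $\ft^*$. Put
$C:=\sum\R_{\ge0}\,\alpha_j$. We call $a\in C$ {\em regular} if it is a regular
value of $\mu^0$, that is, if every set of weights which has $a$ in its cone
spans $\ft^*$. The regular points are open and dense in $C$.

\medskip
\noindent{\bf Convexity Theorem.} {\it For every effective symplectic torus
action on $\R^{2n}$, the momentum image is contained in the weight cone $C$
and contains all regular points of $C$. In particular, its closure is the
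convex polyhedral cone $C$.}
\medskip

The other conclusions of the proper theory fail in this generality. We show
in Section~1 that the image itself need be neither closed nor convex, that
the fibers need not be connected, and that the action need not be
linearizable. The examples come from removing a half-infinite symplectic
cylinder from $\R^4$ without changing the symplectomorphism type. Such
excisions were found by Tang \cite{Tang}, Stratmann \cite{Str}, and Karshon
and Tang \cite{KT} for sets ruled by rays in the kernel of the restricted
form. Our cylinder has no such kernel.

The Convexity Theorem is false for open subsets of $\R^{2n}$, so its proof has
to use a global symplectic property of the space. We express this property by
microlocal sheaves, in three steps.

First, rescaling deforms the action into its linearization. We carry out the
deformation over an approximation $B$ of the classifying space $BT$, and
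quantize it to a family of kernels $K_\xi$, $\xi\in\ft$. The Fourier transform
of this family lives on the momentum image. The tools here are due to
Tamarkin \cite{Tam} and to Guillermou, Kashiwara, and Schapira \cite{GKS}.
Fourier transforms of quantized flows, and cyclic symmetries of their traces,
were used by Chiu \cite{Chiu}.

Second, the trace of $K_\xi$ does not change during the deformation if
$\xi\in\Lambda$, because $\xi$ then acts as the identity. Smith theory extends
this to the elements of $p$-power order in $T$. The argument is a
sheaf-theoretic counterpart of the Smith inequalities in Floer theory due to
Seidel \cite{Sei} and to Shelukhin and Zhao \cite{SZ}, in a form which needs no
finiteness assumption.

Third, we transport Thom classes from the linear action to the given one.
They yield an identity for Euler classes (Proposition~\ref{euler}), modelled
on the relations which circle actions impose on quantum cohomology \cite{MT}.
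Over a point outside $C$, the identity forces the Fourier transform to vanish.
Over a regular point of $C$, it allows us to integrate over the reduced space
throughout the deformation, and so the reduced space cannot become empty.

\section{Exotic actions}

Let $n\ge2$, and write the points of $\C^n$ as $(z_1,z',z_n)$. For $z_1\ne0$ we
use $I=\pi|z_1|^2$ and the angle $\vartheta\in\R/\Z$ of $z_1$, so that the area
form is $dI\wedge d\vartheta$. Fix $c>0$ and a compact set $Z'\subset\C^{n-2}$.
For $0<\varepsilon<c$, put
$$Z:=\{I\ge c\}\times Z'\times\{0\},\qquad
N_\varepsilon:=\{I>c-\varepsilon,\ \operatorname{dist}(z',Z')<\varepsilon,\
|z_n|<\varepsilon\}.$$

\begin{lem}\label{push}
For any $\varepsilon$ and any $L>0$, there is a symplectomorphism with compact
support in $N_\varepsilon$ which maps $Z$ into $\{I>L\}$.
\end{lem}

\begin{proof}
Choose an integer $N$ with $\pi N\varepsilon^2/4>L$, and put
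$\gamma(\vartheta):=\frac\varepsilon2e^{-2\pi iN\vartheta}$. Let
$\chi(z',z_n)$ be a smooth function with compact support in
$\{\operatorname{dist}(z',Z')<\varepsilon,\,|z_n|<\varepsilon\}$ which is $1$
near $Z'\times\{|z_n|\le\varepsilon/2\}$. Set
$$h:=\chi(z',z_n)\,\omega(\gamma(\vartheta),z_n),\qquad
M:=\max|\partial_\vartheta h|,$$
and fix $R>c+L+M$. Let $\beta(I)\in[0,1]$ be $1$ near $[c,R]$, with compact
support in $(c-\varepsilon,\infty)$. We take the time-one map of $\beta h$.

Along every trajectory, $|\dot I|\le M$. A trajectory which starts in $Z$
satisfies, as long as $I\le R$,
$$\vartheta(r)=\vartheta(0),\quad z'(r)=z'(0),\quad
z_n(r)=r\gamma(\vartheta),\quad I(r)=I(0)+\pi N\varepsilon^2r^2/4,$$
since there $\dot z_n=\gamma$ and $\dot I=\omega(\gamma',z_n)$. If this holds up
to $r=1$, then $I(1)>L$. Otherwise $I\ge R$ at some time, and
$I(1)\ge R-M>L$.
\end{proof}

\begin{thm}\label{excise}
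The complement $\C^n\smallsetminus Z$ is symplectomorphic to $\C^n$.
\end{thm}

\begin{proof}
We choose $\varepsilon_j\downarrow0$, $L_j\uparrow\infty$, and maps $f_j$
inductively. Given $\varepsilon_j$, take $L_j$ so large that
$f_1,\dots,f_{j-1}$ are supported in $\{I<L_j\}$, and let $f_j$ be given by
Lemma~\ref{push} for $\varepsilon_j$ and $L_j$. Then
$\psi_j:=f_1\circ\dots\circ f_j$ satisfies
$\psi_j(Z)=f_j(Z)\subset\{I>L_j\}$. As $\psi_j$ has compact support, we can
choose $\varepsilon_{j+1}$ such that
$\psi_j(N_{\varepsilon_{j+1}})\subset\{I>L_j\}$.

Outside $N_{\varepsilon_{j+1}}$ we have $\psi_i=\psi_j$ for all $i\ge j$. So the
$\psi_j$ become locally stationary on $\C^n\smallsetminus Z$, and their limit
is a symplectic embedding. For every $j$, its image contains
$\psi_j(\C^n\smallsetminus N_{\varepsilon_{j+1}})\supset\{I\le L_j\}$. Hence it
is onto.
\end{proof}

If $Z'$ is invariant under the standard torus, Theorem~\ref{excise} carries
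the standard action on $\C^n\smallsetminus Z$ to an action on $\R^{2n}$.

\medskip
\noindent{\bf Example 1.} For $n=2$ we get an action of a $2$-torus on $\R^4$
with momentum image
$$\R_{\ge0}^2\smallsetminus\bigl([c,\infty)\times\{0\}\bigr).$$
This set is not closed, so the action is not symplectically conjugate to a
linear one. Different values of $c$ give non-conjugate actions. The diagonal
circle is not linearizable either: its momentum map is not proper, while that
of its linearization is.

\medskip
\noindent{\bf Example 2.} For $n=3$ and $Z'=\{\pi|z_2|^2=1\}$ we get an action
of a $3$-torus on $\R^6$ with momentum image
$$\R_{\ge0}^3\smallsetminus\bigl([c,\infty)\times\{1\}\times\{0\}\bigr).$$
This set contains $(c,0,0)$ and $(c,2,0)$, but not their midpoint. For the
subtorus with momentum map $(\mu_1,\mu_3)$, the fiber over $(c,0)$ has two
components.

\section{Sheaves and torus actions}

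Let $p$ be an odd prime and $\F:=\F_p$. A {\em sheaf} is an object of the
unbounded derived $\infty$-category of sheaves of $\F$-vector spaces. All
functors are derived, and cohomology has coefficients in $\F$. We write
$\int_y$ for the direct image with proper supports along a variable $y$.

We recall the framework of \cite{KS,Tam,GSch}. For a manifold $Y$, the
{\em Tamarkin category} $\TT(Y)$ consists of the sheaves $F$ on $Y\times\R_t$
which are reproduced by convolution with $\F_{[0,\infty)}$. Equivalently, $F$ is
left orthogonal to the sheaves whose microsupport has non-positive
$dt$-component. We denote by $\ms(F)$ the closure of the set of $w\in T^*Y$ such
that $w+dt$ lies in the microsupport of $F$ for some $t$. For example,
$\ms(\F_{\{t\ge f\}})$ is the graph of $-df$.

For a continuous function $f$ on $Y$, let $F\{f\}$ be the direct image of $F$
under $t\mapsto t+f$. If $f\le g$ on the support of $F$, there is a natural
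morphism $\tau\colon F\{f\}\to F\{g\}$. We write $\tau_c$ if $g-f$ is a
constant $c$. It induces maps $F|_t\to F|_{t-c}$. Since
$\F_{[0,\infty)}=\colim\F_{[-\delta,\infty)}$, we have
\begin{equation}\label{cont}
F=\colim_{\delta\downarrow0}F\{-\delta\}.
\end{equation}
A {\em kernel} $A\in\TT(Y\times Y)$ acts on $F\in\TT(Y\times Y')$: the composite
$A\circ F$ is formed by taking the tensor product, adding the $t$-variables,
and integrating over the middle variable. It commutes with colimits and with
the $\tau_c$. The unit is $\one:=\F_{\Delta\times[0,\infty)}$. As
$\Hom(A,\F_{\Delta\times(0,\infty)}[d])=0$ for all $d$, we get
\begin{equation}\label{hom}
\Hom(A,\one[d])=\Hom(A|_{\Delta\times\{0\}},\F_Y[d]).
\end{equation}
We shall use the following known facts.

\begin{itemize}
\item[(S1)] $F$ vanishes over an open subset of $Y$ if and only if $\ms(F)$ has
no point over it. For closed $\Sigma$, the condition $\ms(F)\subset\Sigma$ is
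stable under cones and colimits.

\item[(S2)] {\em Cut-off} \cite{KSZ,Zh}. For open $U\subset T^*Y$ there is a
morphism of kernels $P_U\to\one$ with the following properties. Call
$F\in\TT(Y\times Y')$ {\em null on $U$} if $\ms(F)$ misses $U\times T^*Y'$. For
every $F$, the cone of $P_U\circ F\to F$ is null on $U$, the object
$P_U\circ F$ is left orthogonal to all objects null on $U$, and
$\ms(P_U\circ F)\subset\overline U\times T^*Y'$. Consequently, $F$ is null on $U$
if and only if $P_U\circ F=0$, and $\one=\colim P_{U_j}$ for any open exhaustion
$U_1\subset U_2\subset\cdots$ of $T^*Y$.

\item[(S3)] {\em Fourier transform} (\cite{Tam}, \S3; the parameter space $Y$
does not affect the proof). For a vector space $E$, the functor
$G\mapsto\widehat G:=\int_\xi G\{-\pa b\xi\}$ is an equivalence
$\TT(E\times Y)\to\TT(E^*\times Y)$, and
$G=\int_b\widehat G\{\pa b\xi\}[\dim E]$. It transforms $\ms$ by
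$(\xi,\sigma,w)\mapsto(-\sigma,\xi,w)$. In particular, if $\sigma=0$ on
$\ms(G)$, then $G$ is pulled back from $Y$.

\item[(S4)] {\em Quantization} \cite{GKS,GSch}. Let $h\colon T^*Y\to\ft^*$ have
compact support and Poisson commuting components, and let $\phi_\xi$ be the
time-one map of $\pa h\xi$. For an open neighbourhood $\Omega$ of $0\in\ft$,
there is an autoequivalence $\Psi$ of $\TT(\Omega\times Y\times Y')$ which
transforms $\ms$ by
$(\xi,\sigma,w,w')\mapsto(\xi,\sigma-h(w),\phi_\xi w,w')$. Over each $\xi$ it
restricts to an autoequivalence $\Psi_\xi$ which transforms $\ms$ by
$\phi_\xi\times1$, and $\Psi_0$ is the identity.
\end{itemize}

We need a version of (S4) without compact supports. For the quantization of a
complete flow, see also \cite{LZ}. Let $T$ act on $T^*Y$ with an invariant
momentum map $J$, and write $\xi\cdot w$ for the action of $\xi\in\ft$. Let
$\Omega\subset\ft$ be a convex open neighbourhood of $0$. Denote by $\TT_J$ the
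full subcategory of those $G\in\TT(\Omega\times Y\times Y')$ for which
$\sigma=-J(w)$ on $\ms(G)$, and by $G_\xi$ the restriction of $G$ to $\xi$.

\begin{prop}\label{quant}
The functor $G\mapsto G_0$ is an equivalence $\TT_J\to\TT(Y\times Y')$. Moreover,
\begin{equation}\label{flow}
\begin{split}
\ms(G)&=\{(\xi,-J(w),\xi\cdot w,w')\mid\xi\in\Omega,\ (w,w')\in\ms(G_0)\},\\
\ms(G_\xi)&=\{(\xi\cdot w,w')\mid(w,w')\in\ms(G_0)\}.
\end{split}
\end{equation}
\end{prop}

\begin{proof}
Let $U\subset T^*Y$ be open, invariant, and relatively compact. Choose an
invariant function $\chi$ with compact support which is $1$ near $\overline U$,
and apply (S4) to $h=\chi J$. Let $q$ be the projection along $\Omega$.

For $G\in\TT_J$, put $G':=\Psi^{-1}G$. Then $\sigma=0$ on the part of $\ms(G')$
over $U$. Identify $\Omega$ with a vector space by a diffeomorphism. By (S3),
the restriction of $\widehat{G'}$ to $\{b\ne0\}$ is null on $U$. So
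$P_U\circ\widehat{G'}$ is supported in $\{b=0\}$, whence
\begin{equation}\label{const}
P_U\circ G'=q^*(P_U\circ G_0).
\end{equation}
By (S2) and (S4), this proves (\ref{flow}) over $U$, and thus everywhere. In
particular, $G_0=0$ implies $G=0$.

Call $H\in\TT_J$ {\em good} if restriction identifies the complexes
$\operatorname{RHom}(H,G)$ and $\operatorname{RHom}(H_0,G_0)$ for all
$G\in\TT_J$. Let $F\in\TT(Y\times Y')$ and $A:=P_U\circ F$. Then $\Psi q^*A$
belongs to $\TT_J$. It is good, because (S2) and (\ref{const}) give
$$\operatorname{RHom}(q^*A,G')=\operatorname{RHom}(q^*A,P_U\circ G')
=\operatorname{RHom}(A,P_U\circ G_0)=\operatorname{RHom}(A,G_0).$$
For an invariant exhaustion $(U_j)$, the sequence $P_{U_j}\circ F$ therefore
lifts to a sequence of good objects. Its colimit is good and restricts to $F$.
If $F=G_0$, this colimit maps to $G$, and the cone is zero since its
restriction is zero. So every object of $\TT_J$ is good.
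\end{proof}

Take $\Omega=\ft$, and let $K\in\TT(\ft\times Y\times Y)$ be the object of
$\TT_J$ with $K_0=\one$. For $F\in\TT(Y\times Y')$, the composite $K\circ F$ lies
in $\TT_J$, by (S2) for the open subset $\{\sigma\ne-J(w)\}$ of
$T^*(\ft\times Y)$. Hence $F\mapsto K\circ F$ is inverse to restriction. Since
$\TT_J$ is stable under translations in $\ft$, we obtain
$K_{\xi+\eta}=K_\xi\circ K_\eta$ as families in $\xi$. These identifications are
associative, as they are determined by their values at $\xi=0$.

We define the {\em spectral transform} of $F$ by
$$\Phi(F):=\widehat K\circ F\ \in\ \TT(\ft^*\times Y\times Y'),$$
and write $\Phi(F)_a$ for its restriction to $b=a$. Proposition~\ref{quant},
(S1), and (S3) yield the following

\medskip
\noindent{\bf Corollary.} {\it The functor $\Phi$ is fully faithful, and
$\Phi(K_\eta\circ F)=\Phi(F)\{\pa b\eta\}$ naturally in $F$. The support of
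$\Phi(F)$ in $\ft^*\times Y\times Y'$ is the closure of the set of points
$(J(w),y,y')$, where $(w,w')\in\ms(F)$ lies over $(y,y')$.}

\section{Smith theory for kernels}

For a kernel $A$ on $Y$, put $\Tr_t(A):=\Gamma_c(Y,A|_{\Delta\times\{t\}})$. Our
kernels may be unbounded complexes, to which the localization theorem does not
apply directly. For tensor powers this causes no harm.

\begin{lem}\label{smith}
Let $Y$ be connected and oriented. If $\Tr_{pt}(A^{\circ p})=0$, then
$\Tr_t(A)=0$.
\end{lem}

\begin{proof}
Let $W$ be the manifold of all $(y_1,\dots,y_p,t_1,\dots,t_p)$ with
$\sum t_i=pt$. The cyclic permutation $g$ generates an action of $\Z/p$ on $W$
with fixed set $Y$. Represent the pull-back of $A$ under $(y_1,y_2,t_1)$ by a
complex $G$. The complex
$$N(G):=G\otimes g^*G\otimes\dots\otimes(g^{p-1})^*G$$
is equivariant. We have $\Gamma_c(Y,G)=\Tr_t(A)$ and
$\Gamma_c(W,N(G))=\Tr_{pt}(A^{\circ p})=0$. Hence $H^*_{c,\Z/p}(W,N(G))=0$.

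Suppose that $0\ne x\in H^i_c(Y,G)$. The complex $G$ is an increasing union of
bounded subcomplexes. So $x$ comes from a class $x_0\in H_c^i(Y,G_0)$ with
$G_0\subset G$ bounded. Form the Steenrod power
$x_0^{\otimes p}\in H^{pi}_{c,\Z/p}(Y,N(G_0))$. As the action on
$W\smallsetminus Y$ is free, $H^*_{c,\Z/p}(W\smallsetminus Y,N(G_0))$ vanishes in
large degrees. Thus if $h$ generates $H^2(B\Z/p)$, the class
$h^lx_0^{\otimes p}$ extends to $W$ for large $l$. Mapping $N(G_0)$ to $N(G)$, we
conclude that $h^lx^{\otimes p}=0$.

By Verdier duality, there is a morphism $\theta\colon G|_Y\to\F_Y[\dim Y-i]$
such that $\theta(x)$ generates $H_c^{\dim Y}(Y)$. Represent it by a chain map
into an injective resolution. Its $p$-th tensor power is equivariant, so
$h^l\theta(x)^{\otimes p}=0$. But the Steenrod power of the top class
$\theta(x)$ is a non-zero multiple of $h^{(p-1)\dim Y/2}\theta(x)$ (\cite{SE},
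chap.~VII), and no power of $h$ annihilates it.
\end{proof}

\section{Deformation to the linear action}

We return to the action of $T$ on $V$. Fix a basis
$\lambda_1,\dots,\lambda_k$ of $\Lambda^*$, so that $T=(S^1)^k$. From now on, $p$
exceeds the absolute values of all $k\times k$ minors of the weights. Choose a
Euclidean norm on $\ft$ such that $|\pa{\alpha_j}\xi|<\frac12$ for all $j$ on the
open unit ball, and let $\Omega$ be this ball.

For an integer $m\ge1$, to be chosen later, put
$$E:=(S^{2m+1})^k,\qquad B:=E/T,\qquad X:=E\times_TV,\qquad Y:=X\times\R_s,$$
where $X$ is formed with the {\em linearized} action. Thus $X$ is a sum of
Hermitian line bundles over $B$, and $\mu^0$ is defined on $X$. We identify
$H^*(B)$ with $\F[\lambda_1,\dots,\lambda_k]/(\lambda_i^{m+1})$, so that the
$j$-th line bundle has Euler class $\alpha_j$. Projections along the fibers $V$
are denoted by $\varpi$.

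\begin{prop}\label{family}
There is a smooth map $\nu\colon Y\to\ft^*$ which vanishes on the zero section
and which is, on each fiber of $Y\to B\times\R$, the momentum map of a
$T$-action fixing the origin. For $s\le0$ it equals $\mu^0$. For $s\ge1$ it is
independent of $s$ and maps each fiber onto $\mu(V)$.
\end{prop}

\begin{proof}
We use the Alexander trick. For a symplectomorphism $\Theta$ of $V$ fixing $0$,
the maps $\Theta_\kappa(z):=\kappa^{-1}\Theta(\kappa z)$ form a smooth family of
symplectomorphisms for $\kappa\in[0,1]$, where $\Theta_0=d\Theta(0)$. Let
$\kappa(s)\in[0,1]$ be smooth, $0$ for $s\le0$, and $1$ for $s\ge1$. The actions
$\varphi^s_g:=(\varphi_g)_{\kappa(s)}$ have the momentum maps
$\mu^s(z)=\kappa(s)^{-2}\mu(\kappa(s)z)$. These extend smoothly by $\mu^0$ where
$\kappa(s)=0$.

We look for a smooth family of symplectomorphisms $\Theta(e,s)$, $e\in E$, which
fix $0$ with derivative $1$, are the identity for $s\le0$, are independent of
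$s$ for $s\ge1$, and satisfy
$$\Theta(eg,s)=(\varphi^s_g)^{-1}\,\Theta(e,s)\,\varphi_g^0 .$$
Locally over $B$, we get such a family by putting $\Theta=1$ along a section of
$E$. Suppose that $\Theta$ and $\Theta'$ are given over open sets $B_1$ and $B_2$.
Take a smooth $\kappa'\colon B_1\cup B_2\to[0,1]$ which is $0$ near
$B_1\smallsetminus B_2$ and $1$ near $B_2\smallsetminus B_1$. Then
$\Theta\,(\Theta^{-1}\Theta')_{\kappa'}$ defines such a family over $B_1\cup B_2$,
because rescaling commutes with conjugation by the linear maps $\varphi_g^0$.
Finitely many steps give $\Theta$ over $B$. Put
$\nu([e,z],s):=\mu^s(\Theta(e,s)z)$.
\end{proof}

A covector $w\in T^*Y$ at $(x,s)$ restricts on the fiber to $\omega(u,\cdot)$ for
a unique vector $u$. Define
\begin{equation}\label{J}
z:=\tfrac12x-u,\qquad J(w):=\nu(z,s).
\end{equation}

\begin{lem}\label{action}
The map $J$ is an invariant momentum map of a $T$-action on $T^*Y$. This action
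preserves the projection to $B\times\R$.
\end{lem}

\begin{proof}
Trivialize $Y$ over a chart of $B\times\R$ with cotangent coordinates $(q,q^*)$.
The remaining coordinates $z$ and $\bar z:=\frac12x+u$ split $T^*V$ into a copy
of $V$ and a copy with the opposite form. So the components of $J$ commute. The
flow of $\pa J\xi$ fixes $q$ and $\bar z$, moves $z$ by the action on the fiber
over $q$, and satisfies $\dot q^*=-\partial_q\pa\nu\xi$. Hence it is complete.

For $\xi\in\Lambda$, the time-one map only changes $q^*$. As this map is
symplectic, the increment does not depend on $z$. It vanishes at $z=0$, since
the origin is fixed and $\nu=0$ there for all $q$.
\end{proof}

Let $K$ and $\Phi$ belong to this action. By (\ref{flow}), $K$ is supported on
$Y\times_{B\times\R}Y$. Therefore, composition with $K$ commutes with restriction
to open sets of values of $s$. It is also linear over $H^*(B)$, which always
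acts through the first factor. The next result is the place where we use that
the action is defined on all of $V$. Put $\Lambda_p:=\Z[1/p]\,\Lambda$, a dense
subgroup of $\ft$.

\begin{prop}\label{rigid}
Let $\eta\in\Lambda_p$, and let $I\subset\R_s$ be a half-open interval or a
closed half-line. Then $\Tr_t(K_\eta\otimes\F_I)=0$ for all $t$. Moreover,
restriction to $\{s<0\}$ is bijective on $\Hom(K_\eta,\one[d])$ for all $d$.
\end{prop}

\begin{proof}
If $\eta\in\Lambda$, then $\ms(K_\eta)=\ms(\one)$ by (\ref{flow}). So $K_\eta$ is
the direct image of an object on the diagonal whose $\ms$ lies in the zero
section. By (S3), this object is constant in $s$. Since $\Gamma_c(I,\F)=0$, the
first claim holds for $\eta$. It extends to $\Lambda_p$ by Lemma~\ref{smith}
and induction, because $(K_\eta\otimes\F_I)^{\circ p}=K_{p\eta}\otimes\F_I$.

By (\ref{hom}) and Verdier duality, the restriction map is dual to the map
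induced by $\Tr_0(K_\eta\otimes\F_{(-\infty,0)})\to\Tr_0(K_\eta)$. The cone of the
latter is $\Tr_0(K_\eta\otimes\F_{[0,\infty)})=0$.
\end{proof}

On the linear side, the kernel can be computed.

\begin{lem}\label{linear}
For $\xi\in\Omega$ and $s<0$, as families in $\xi$,
$$K|_\Delta\cong\varpi^*\varpi_!\,\F_{\{t\ge\pa{\mu^0}\xi\}}[2n],\qquad
\varpi_!(K|_\Delta)\cong\varpi_!\,\F_{\{t\ge\pa{\mu^0}\xi\}} .$$
\end{lem}

\begin{proof}
Put $Q_\xi(v):=\sum\tan(\pi\pa{\alpha_j}\xi)|v_j|^2$. For $x,x',v$ in the same
fiber, consider
$$\int_v\F_{\{t\,\ge\,Q_\xi(v)+\omega(v,x-x')+\frac12\omega(x,x')\}}[2n].$$
At $\xi=0$ this is $\one$. By (S3), its $\ms$ arises from the $v$ with
$\omega(x-x',\cdot)=dQ_\xi(v)$, and there $u=\frac12x'-v$ and
$\sigma=-\partial_\xi Q_\xi(v)$. Thus
$z_j=(1-i\tan(\pi\pa{\alpha_j}\xi))v_j$, which gives $\sigma=-\mu^0(z)$. By
Proposition~\ref{quant}, the displayed kernel is $K$.

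Now put $x=x'$. Multiplying $v_j$ by the square root of
$\tan(\pi\pa{\alpha_j}\xi)/(\pi\pa{\alpha_j}\xi)$ turns $Q_\xi$ into
$\pa{\mu^0}\xi$. This proves the first formula, and the second follows from
$\varpi_!\F=\F[-2n]$.
\end{proof}

\section{An identity for Euler classes}

Fix $\zeta\in\Lambda_p\cap\Omega$. Let $X_\zeta\subset X$ be the sum of the line
bundles with $\pa{\alpha_j}\zeta\le0$. Its normal bundle has the Euler class
$$e=e_\zeta:=\prod_{\pa{\alpha_j}\zeta>0}\alpha_j ,$$
whose cohomological degree we call $d$. By a {\em family} of morphisms over an
interval we mean a morphism of sheaves on the product with that interval. If
source and target are constant along the interval, then so is the family.

\begin{lem}\label{thom}
For $r\in\Z[1/p]\cap(0,1]$, there are morphisms
$\theta_r\colon K_{r\zeta}\to\one[d]$ with
\begin{equation}\label{prod}
\theta_r\,(K_{r\zeta}\circ\theta_{r'})=e\,\theta_{r+r'}\qquad(r+r'\le1).
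\end{equation}
Over $\{s<0\}$ they belong to a family $\theta_r$, $r\in[0,1]$, with
$\theta_0=e$.
\end{lem}

\begin{proof}
We first work over $\{s<0\}$. By (\ref{hom}) and Lemma~\ref{linear}, the families
$K_{r\zeta}\to\one[d]$ over $[0,1]$ form the cohomology group with supports
$$H^d_\Sigma([0,1]\times X),\qquad
\Sigma:=\{(r,x)\mid r\pa{\mu^0(x)}\zeta\le0\}.$$
This identification is $H^*(B)$-linear. We scale it so that at $r=0$ the
identity corresponds to $1$. Since $[0,1]\times X_\zeta\subset\Sigma$, the Thom
class of $X_\zeta$ defines a family $\theta_r$ with $\theta_0=e$.

For fixed $r>0$, both sides of (\ref{prod}) are families over $r'\in[0,1-r]$,
and they agree at $r'=0$. As $\Sigma$ is a product over $[r,1]$, they agree for
all $r'$.

By Proposition~\ref{rigid}, the $\theta_r$ with $r\in\Z[1/p]$ extend uniquely to
all $s$, and (\ref{prod}) remains valid.
\end{proof}

Applying $\Phi$, we get morphisms
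$\hat\theta_r\colon\widehat K\{r\pa b\zeta\}\to\widehat K[d]$ with
$\hat\theta_r\hat\theta_{r'}=e\,\hat\theta_{r+r'}$. Here and below, translations
and shifts of morphisms are suppressed. By composition, the $\hat\theta_r$ act on
every $\Phi(F)$, naturally in $F$.

Call $D\in\TT(Y\times Y')$ {\em admissible} if it is pulled back from an object
of $\TT(X\times Y')$ whose $\ms$ lies over a compact subset of $T^*X$.

\begin{prop}\label{euler}
Let $D$ be admissible, and let $a\in\ft^*$ satisfy $c:=\pa a\zeta>0$. For every
$\delta>0$, we have
\begin{equation}\label{key}
e^2\,\tau_\delta=e\,\hat\theta_1\,\tau_{c+\delta}
\end{equation}
as morphisms $\Phi(D)_a\{-\delta\}\to\Phi(D)_a[2d]$.
\end{prop}

\begin{proof}
The map $J$ is bounded on $\ms(D)$. By the Corollary of
Proposition~\ref{quant}, $b$ is bounded on the support of $\Phi(D)$. So there is
an $r_0\in(0,1]$ such that
$$\tau\colon\Phi(D)\{-\delta\}\longrightarrow\Phi(D)\{r\pa b\zeta\}$$
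is defined for $0\le r\le r_0$. It equals $\Phi(\iota_r)$ for a unique morphism
$\iota_r\colon D\{-\delta\}\to K_{r\zeta}\circ D$. By Fourier inversion,
$\iota_r=\int_b\tau\,[k]$. Hence the $\iota_r$ form a family, and
$\iota_0=\tau_\delta$. Consider
$$(\theta_r\circ D)\,\iota_r\colon D\{-\delta\}\longrightarrow D[d].$$
Over $\{s<0\}$, this is a family of morphisms between objects which do not
depend on $r$. So it is constant, with value $e\tau_\delta$.

Now let $r=1/N\le r_0$, where $N$ is a power of $p$. Then the morphism is defined
for all $s$. As $D$ does not depend on $s$, it equals $e\tau_\delta$ everywhere.
Applying $\Phi$ and restricting to $b=a$, we obtain
\begin{equation}\label{step}
\hat\theta_{1/N}\,\tau_{c/N+\delta}=e\,\tau_\delta .
\end{equation}
Put $f_i:=\hat\theta_{i/N}\,\tau_{ic/N+\delta}$ for $1\le i\le N$. For $i<N$,
Eqs.~(\ref{prod}) and (\ref{step}) give
$$e f_{i+1}=\hat\theta_{i/N}\,\bigl(\hat\theta_{1/N}\,\tau_{c/N+\delta}\bigr)\,
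\tau_{ic/N}=e f_i .$$
Thus $ef_N=ef_1=e^2\tau_\delta$, which is (\ref{key}).
\end{proof}

The number $N$ of steps depends on $D$ and $\delta$, but the gain $c$ and the
exponent of $e$ do not. This uniformity takes the place of properness.

\section{The Convexity Theorem}

We begin with the upper bound.

\begin{prop}\label{upper}
The image $\mu(V)$ is contained in $C$.
\end{prop}

\begin{proof}
The rational cone $C$ is an intersection of half-spaces $\{\pa\cdot\zeta\le0\}$
with $\zeta\in\Lambda_p\cap\Omega$. For such a $\zeta$ we have $e_\zeta=1$. Let
$f\ge0$ be a smooth function on $X$ with compact support. Then
$D:=\F_{\{0\le t<f(x)\}}\in\TT(Y)$ is admissible, and $\tau_L$ vanishes on $D$
for $L>\max f$.

Assume that $c=\pa a\zeta>0$. Iteration of (\ref{key}) gives
$\tau_\delta=\hat\theta_1^{\,l}\,\tau_{lc+\delta}$ on $\Phi(D)_a$ for all $l$.
Hence $\tau_\delta=0$ for all $\delta>0$, and (\ref{cont}) shows that
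$\Phi(D)_a=0$. So $\Phi(D)$ is supported in $\{\pa b\zeta\le0\}$.

On the other hand, $\ms(D)$ contains the zero covector at $(x,s)$ whenever
$f(x)>0$. By (\ref{J}) and the Corollary of Proposition~\ref{quant}, this implies
$\pa{\nu(x/2,s)}\zeta\le0$. Take $s=1$ and let $f$ vary.
\end{proof}

For the lower bound we need a fact about the linearized action. Let $a\in C$ be
regular. By Carath\'eodory's Theorem, $a$ lies in the cone of $k$ linearly
independent weights, and all its coefficients are positive. Let $V'\subset V$ be
the sum of the corresponding axes, and put $M:=(\mu^0)^{-1}(a)\subset V$. For
$N\ge1$, let $T$ act factorwise on $S:=(S^{2N-1})^k$, and set
$$q:=2n-2k+k(2N-1).$$

\begin{lem}\label{top}
Suppose that the integral over $S$ of a class in $H^q_{c,T}(M\times S)$ is the
restriction to $M$ of the Thom class of $V'\subset V$. Then the Gysin image of this
class in $H^{q+k}_{c,T}(V\times S)$ is non-zero.
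\end{lem}

\begin{proof}
The regular level set $M$ is an oriented manifold. It is connected, since
$z\mapsto(|z_j|^2)_j$ maps it properly onto a convex set, with tori as fibers.
The order of each stabilizer on $M$ divides a non-zero minor of the weights, so
it is prime to $p$. Thus $H^*_{c,T}(M)=H^*_c(M/T)$, where $M/T$ is a connected
oriented orbifold of dimension $2n-2k$. The subspace $V'$ meets $M$
transversally in a single orbit. So its Thom class restricts to a generator of
$H^{2n-2k}_c(M/T)\cong\F$. Consequently, the given class is non-zero.

As $T$ acts freely on $S$, the quotients $(M\times S)/T\subset(V\times S)/T$ are
connected oriented manifolds of dimensions $q$ and $q+k$. The Gysin map between
their top compactly supported cohomology groups is bijective.
\end{proof}

\begin{thm}\label{main}
Let a torus act effectively and symplectically on $V=\R^{2n}$, with momentum map
$\mu$ vanishing at a fixed point, and let $C$ be the cone of the weights at this
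point. Then $\mu(V)\subset C$, and $\mu(V)$ contains every regular point of $C$.
In particular, $\overline{\mu(V)}=C$.
\end{thm}

\begin{proof}
The inclusion is Proposition~\ref{upper}. Suppose that $a\in C$ is regular and
$a\notin\mu(V)$.

\smallskip
{\em Step 1: Constants.} Let $A$ run through the sets of weights which do not
span $\ft^*$. As $a$ is not in the cone of $A$, there is a
$\zeta_A\in\Lambda_p\cap\Omega$ with $\pa a{\zeta_A}>0$ and
$\pa\alpha{\zeta_A}\le0$ for all $\alpha\in A$. Write $e_A:=e_{\zeta_A}$.

By the choice of $p$, the weights which vanish at a given non-zero point of
$\Lambda\otimes\overline\F$ form such a set $A$, and $e_A$ does not vanish at that
point. By the Nullstellensatz, there is an $N_0$ such that
\begin{equation}\label{ideal}
\lambda_1^{N_0},\dots,\lambda_k^{N_0}\ \in\
\sum_Ae_A^5\,\F[\lambda_1,\dots,\lambda_k].
\end{equation}
Put $N:=2^kN_0$, and take $V'$, $M$, $S$, and $q$ as above. None of these depends
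on $m$. We now fix $m>q+k$. Then $H_c^j(E\times_T\,\cdot\,)$ agrees with
$H^j_{c,T}$ for $j\le q+k$.

Choose $\rho>0$ with $2\rho\le\pa a{\zeta_A}$ for all $A$. Choose
$\eta\in\Lambda_p\cap\Omega$ such that the weights of $V'$ are positive on $\eta$
and $\pa a\eta<\rho$.

\smallskip
{\em Step 2: Sheaves on $B$.} For a locally closed set $O\subset\ft\times\R_s$,
define sheaves on $B$ by
$$\CC_t(O):=\int_{(\xi,s)\in O}\varpi_!(K|_\Delta)\{-\pa a\xi\}\big|_t,\qquad
\WW(O):=\operatorname{fib}\bigl(\CC_\rho(O)\xrightarrow{\ \tau_{2\rho}\ }
\CC_{-\rho}(O)\bigr).$$
They depend on $O$ as cohomology with compact supports does. Put $I:=[-1,2]$ and
$$O:=\bigl(\Omega\times\{-1\}\bigr)\cup\bigl(\ft\times(-1,2]\bigr),$$
an open subset of $\ft\times I$. The Gysin morphism
$\F_{\{\eta\}}[-k]\to\F_\Omega$ and the restriction to $\xi=0$ give morphisms
\begin{equation}\label{chain}
\WW(\{\eta\}\times I)[-k]\xrightarrow{\ \gamma\ }\WW(O)
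\xrightarrow{\ \varepsilon\ }\WW(\{0\}\times I),
\end{equation}
which commute with restriction to $s=-1$ and to $s=2$. Since $K_0=\one$, the last
term is $\varpi_!\F_X$, and both of its restrictions are isomorphisms.

\smallskip
{\em Step 3: The end $s=-1$.} We compute with Lemma~\ref{linear}. For
$b\in\ft^*$, the set $\{\xi\in\Omega\mid\pa{b-a}\xi\le t\}$ is all of $\Omega$ if
$|b-a|\le t$. Otherwise it is empty or homeomorphic to a closed half-space, and
its compactly supported cohomology vanishes. Hence
$$\CC_t(\Omega\times\{-1\})=\varpi_!\F_{\{|\mu^0-a|\le t\}}[-k],\qquad
\CC_t(\{(\eta,-1)\})=\varpi_!\F_{\{\pa{\mu^0-a}\eta\le t\}}.$$
Both vanish for $t=-\rho$. For the second one, note that $\pa a\eta-\rho<0$, and
that a sublevel set of a quadratic form at a negative level is a product with a
closed half-line. So at $s=-1$, the sequence (\ref{chain}) becomes
$$\varpi_!\F_{Z_1}[-k]\longrightarrow\varpi_!\F_{Z_2}[-k]\longrightarrow
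\varpi_!\F_X,$$
where $Z_1:=\{\pa{\mu^0-a}\eta\le\rho\}$ and $Z_2:=\{|\mu^0-a|\le\rho\}$. The
first map is restriction.

The second map is induced, through $\mu^0$, by a morphism
$\F_{\{|b-a|\le\rho\}}[-k]\to\F_{\ft^*}$. This morphism is non-zero. Indeed, on
$\Gamma_c$ it is the restriction from
$\{(b,\xi)\in\ft^*\times\Omega\mid\pa{b-a}\xi\le\rho\}$ to $\xi=0$, which is an
isomorphism because the fibers over $\xi\ne0$ are closed half-spaces. The space
of such morphisms is one-dimensional. So, up to a non-zero scalar, $\varepsilon$
is the restriction to $E\times_TM$ followed by the Gysin map into $X$.

Finally, $\pa{\mu^0}{\zeta_A}>0$ on $Z_2$. Thus $Z_2$ misses $X_{\zeta_A}$, and
$e_A$ vanishes on $Z_2$. It follows that $e_A$ annihilates
$H^*(B,\WW(\Omega\times\{-1\}))$.

\smallskip
{\em Step 4: The end $s=2$.} Exhaust $T^*X$ by relatively compact open sets
$U_j$, and let $D_j\in\TT(Y\times X)$ be the pull-back of $P_{U_j}$. The $D_j$ are
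admissible. Their colimit is the unit kernel of $Y$, with the redundant second
coordinate $s'=s$ omitted. In this sense,
\begin{equation}\label{lim}
\widehat K_a=\colim_j\Phi(D_j)_a .
\end{equation}
Over $\{s>1\}$, the values of $J$ on $\ms(D_j)$ lie in a compact subset of
$\mu(V)$. As $a\notin\mu(V)$, the sheaves $\Phi(D_j)_a$ vanish there, and so does
$\widehat K_a$. Hence
\begin{equation}\label{empty}
\WW(\ft\times\{2\})=0 .
\end{equation}

\smallskip
{\em Step 5: Annihilation.} Put
$$H_t:=H^*\bigl(B,\CC_t(\ft\times(-1,2])\bigr)
=H^*\Tr_t(\widehat K_a\otimes\F_{(-1,2]}).$$
By (\ref{cont}) and (\ref{lim}), every element of $H_t$ has the form
$\tau_\delta v$, where $\delta>0$ and $v\in H_{t+\delta}$ comes from some $D_j$.
Apply Proposition~\ref{euler} with $\zeta=\zeta_A$ and $c=\pa a{\zeta_A}$. It
gives
$$e_A^2=e_A\hat\theta_1\tau_c=\tau_c\,e_A\hat\theta_1\qquad\text{on }H_t$$
for all $t$. Since $c\ge2\rho$, the class $e_A^2$ annihilates the kernel and the
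cokernel of $\tau_{2\rho}\colon H_\rho\to H_{-\rho}$. So $e_A^4$ annihilates
$H^*(B,\WW(\ft\times(-1,2]))$. Together with Step~3, this shows that $e_A^5$
annihilates $H^*(B,\WW(O))$. By (\ref{ideal}), the $\lambda_i^{N_0}$ do the same.

Let $B':=E\times_TS$, and pull all sheaves back to $B'$. The map $B'\to B$ is a
tower of $k$ sphere bundles with Euler classes $\pm\lambda_i^N$. By the Gysin
sequence, the cohomology of $\WW(O)$ on the $j$-th stage is annihilated by all
$\lambda_i^{2^jN_0}$. So each Euler class acts as zero, and integration over the
fiber
\begin{equation}\label{onto}
H^*(B',\WW(O))\longrightarrow H^{*-k(2N-1)}(B,\WW(O))
\end{equation}
is surjective.

\smallskip
{\em Step 6: The contradiction.} The subbundle $E\times_TV'$ meets $Z_1$ in a
compact set. Its Thom class therefore defines an element
$$\chi\in H_c^{2n-2k}(Z_1)=H^{2n-2k}(B,\WW(\{(\eta,-1)\})).$$
By Proposition~\ref{rigid} for the interval $(-1,2]$, it extends to a class
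$\chi_I$ with coefficients in $\WW(\{\eta\}\times I)$. By (\ref{onto}),
$\gamma(\chi_I)$ is the fiber integral of some
$\widetilde\chi\in H^*(B',\WW(O))$. The class $\varepsilon(\widetilde\chi)$
vanishes at $s=2$ by (\ref{empty}). By Step~2, it also vanishes at $s=-1$.

Restrict $\widetilde\chi$ to $s=-1$, and then from $Z_2$ to $E\times_TM$. By
Step~3, we obtain a class in $H^q_{c,T}(M\times S)$ whose integral over $S$ is the
restricted Thom class of $V'$, and whose Gysin image is zero. This contradicts
Lemma~\ref{top}.
\end{proof}

For $k=1$, every non-zero point of $C$ is regular. For $k=n$, every interior
point of $C$ is regular. Thus we have the following

\medskip
\noindent{\bf Corollary.} {\it The Hamiltonian of a non-trivial circle action on
$\R^{2n}$ maps onto $\R$ or onto a closed half-line, and each of its local extrema
is global. The momentum image of an effective action of an $n$-torus on $\R^{2n}$
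lies between an open simplicial cone and its closure.}

\medskip
\noindent{\bf Remarks. 1.} By Examples~1 and~2, Theorem~\ref{main} cannot be
improved to $\mu(V)=C$. The values omitted in these examples lie on the boundary
of $C$. We do not know whether a non-regular interior point of $C$ can be omitted.

{\bf 2.} Example~2 shows that the closedness hypothesis in the local-to-global
principles of \cite{BOR,RS} cannot be dropped, even for momentum maps defined on
all of $\R^6$. By Theorem~\ref{main}, what is lost on $\R^{2n}$ without this
hypothesis is confined to finitely many walls of the weight cone.

\end{document}
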